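\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\T{\mathbb T}
\def\ep{\varepsilon}\def\om{\omega}\def\al{\alpha}
\def\DC{\mathrm{DC}}
\def\dist{\operatorname{dist}}\def\pr{\operatorname{pr}}
\def\im{\operatorname{Im}}\def\re{\operatorname{Re}}\def\supp{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\title[A non-perturbative Bethe--Sommerfeld theorem]{A non-perturbative Bethe--Sommerfeld theorem for multi-frequency quasiperiodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
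We consider quasiperiodic Schr\"odinger operators on $\Z$ with $d\ge2$ frequencies, and their duals on $\Z^d$. For every trigonometric polynomial that is not a function of a single linear form, and for almost every frequency, we show that spectral gaps cannot accumulate at an energy with positive Lyapunov exponent. The same holds for generic analytic potentials. In particular, if the exponent is positive on the spectrum, then the spectrum is a finite union of intervals. No largeness of the coupling is assumed.
\end{abstract}
\maketitle

\section{Definitions and results}
\subsection{Quasiperiodic operators on $\Z^d$}
Let $d\ge2$ and $\T=\R/2\pi\Z$. Fix $r>0$. Denote by $\mathcal A_r$ the Banach space of real functions on $\T^d$ that extend holomorphically to $|\im x|<r$ and continuously to $|\im x|\le r$, with the supremum norm $\|\cdot\|_r$. The {\it rank} of $F=\sum\hat F(m)e^{i\ip mx}\in\mathcal A_r$ is the dimension of the linear span of $\supp\hat F$. Thus the rank is at least two unless $F(x)=f(\ip mx)$ for some $m\in\Z^d$.

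For $\om\in\T^d$ and $\theta\in\T$, consider the following operator on $\ell^2(\Z^d)$:
\begin{equation}\label{eq_H}
(H\psi)(n)=\sum_m\hat F(m)\psi(n+m)+2\cos(\theta+\ip n\om)\psi(n).
\end{equation}
The frequency will belong to one of the compact sets
$$
\DC(\kappa)=\{\om\colon\dist(\ip n\om,2\pi\Z)\ge\kappa|n|^{-d-1}\ \text{ for all }n\in\Z^d\setminus\{0\}\},\qquad\kappa>0,
$$
whose union has full measure.

\subsection{Bloch waves and the Lyapunov exponent}
On Bloch waves $\sum_j\varphi(j)e^{ij\theta}e^{i\ip n{x+j\om}}$ with quasimomentum $x\in\T^d$, the operator $H$ acts as
\begin{equation}\label{eq_h}
(h(x)\varphi)(j)=\varphi(j+1)+\varphi(j-1)+F(x+j\om)\varphi(j),\qquad\varphi\in\ell^2(\Z).
\end{equation}
This is the Schr\"odinger operator with $d$ frequencies and potential $F$. By Aubry duality (see, for example, \cite{Puig}), the operators \eqref{eq_H} and \eqref{eq_h} have the same spectrum $\Sigma$. It does not depend on $\theta$ or $x$ and has no isolated points. A {\it gap} is a bounded component of $\R\setminus\Sigma$. For $E\in\R$, put
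$$
A(x)=\begin{pmatrix}E-F(x)&-1\\1&0\end{pmatrix},\qquad A_n(x)=A(x+(n-1)\om)\cdots A(x),\qquad u_n=\frac1n\log\|A_n\|.
$$
Let $L_n$ be the mean of $u_n$ over $\T^d$. The {\it Lyapunov exponent} is $L(E)=\lim L_n=\inf L_n$. Being an infimum of continuous functions, it is upper semicontinuous in $(F,\om,E)$.

Informally, the Fermi surface at energy $E$ is the set of $x$ for which $h(x)$ has the eigenvalue $E$, with an eigenfunction concentrated near the origin. Only a finite-scale version of it, defined in Section \ref{sec_real}, enters the proofs.

\subsection{Main results}
For periodic operators on $\Z^d$, Filonov and Kachkovskiy \cite{FK} study flat bands, overlapping of bands, and level sets of band functions. We consider two quasiperiodic counterparts of their questions.
\begin{enumerate}
\item Do the bands overlap enough to leave only finitely many gaps?
\item Can the Fermi surface contain a flat piece?
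\end{enumerate}

Question (1) is the Bethe--Sommerfeld problem. In the continuum, it was solved for periodic potentials in \cite{Par}, and for finite quasiperiodic sums with generic frequencies in \cite{KPS}. Small periodic potentials on $\Z^d$ are treated in \cite{HJ,FK}. For \eqref{eq_h} with one frequency, the answer is negative: Goldstein and Schlag \cite{GS11} proved that, for almost every frequency, the spectrum is a Cantor set in the regime $L>0$.

Chulaevsky and Sinai \cite{CS} conjectured that, with two frequencies, the spectrum can be an interval for generic large potentials. Goldstein, Schlag and Voda \cite{GSV} proved this at sufficiently large coupling, for every Diophantine frequency and for analytic Morse functions satisfying several additional conditions. The genericity of these conditions is the subject of \cite{Piao}. Under the sole assumption $L>0$, the paper \cite{GSV} gives finite-scale criteria for the presence of intervals, but their verification requires a large coupling, depending on the potential and on the frequency. To our knowledge, it was not known whether $L>0$ forces the spectrum to contain even one interval.

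Question (2) describes the obstruction. A gap opens when the Fermi surface nearly coincides with one of its translates by $m\om$. If $F$ has rank one, the surface consists of parallel hyperplanes, and such coincidences occur for infinitely many $m$ as $E$ varies. At large coupling, the shape of the surface can be read off from the level sets of $F$. In general, no such approximation is available.

Our main results are as follows.

\begin{theorem}\label{th_main}
Let $F$ be a real trigonometric polynomial of rank at least two. Then, for almost every $\om\in\T^d$, every $E$ with $L(E)>0$ has a neighborhood that meets only finitely many gaps. In particular, if $L>0$ on $\Sigma$, then $\Sigma$ is a finite union of non-degenerate closed intervals.
\end{theorem}

\begin{theorem}\label{th_generic}
The conclusion of Theorem $\ref{th_main}$ holds for all $F$ in a dense $G_\delta$ subset of $\mathcal A_r$.
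\end{theorem}

Herman's lower bound on $L$ gives explicit ranges of parameters. Denote by $\mathfrak m_d$ the Mahler measure of $z_1+\ldots+z_d$, that is, the geometric mean of $|e^{ix_1}+\ldots+e^{ix_d}|$ over $\T^d$. One has $\mathfrak m_d\ge\mathfrak m_2=1$.

\begin{cor}\label{cor_explicit}
Each of the following operators has finitely many gaps for almost every $\om$.
\begin{enumerate}
\item The operator \eqref{eq_h}, where $F$ is a trigonometric polynomial of rank at least two and $|\hat F(m)|>1$ for some vertex $m$ of the convex hull of $\supp\hat F$.
\item The operator $\Delta+2\lambda\cos(\theta+\ip n\om)$ on $\ell^2(\Z^d)$, where $(\Delta\psi)(n)=\sum_{|m-n|=1}\psi(m)$, $d\ge2$ and $|\lambda|<\mathfrak m_d$.
\end{enumerate}
\end{cor}

For $d=1$, the operator in (2) is the almost Mathieu operator, which has Cantor spectrum for all $\lambda\ne0$ and all irrational frequencies \cite{AJ}. The assumption on the rank is necessary by \cite{GS11}. Thus, for non-constant trigonometric polynomials and typical frequencies, the rank alone decides between Cantor and band structure in the regime $L>0$. For small potentials, where $L$ vanishes on $\Sigma$, one expects dense gaps with any number of frequencies; see \cite{El} for the continuous setting.

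We do not claim that $\Sigma$ is connected, and our bound on the number of gaps depends on $\om$. We do not know whether Theorem \ref{th_main} holds for every analytic $F$ of rank at least two, or for every Diophantine $\om$.

Section \ref{sec_lines} gives a finite-scale criterion for a large deviation estimate to hold on {\it every} line with a given direction. Such an estimate excludes flat pieces. In Section \ref{sec_real}, we deduce from it that typical closed loops in $\T^d$ carry no double resonances, and a homotopy argument then bounds the gap labels. In Section \ref{sec_complex}, we verify the criterion at a large imaginary quasimomentum and continue it back to the real torus.

The use of complex quasimomenta goes back to Thomas \cite{Th} and is also central in \cite{FK}; for cocycles, see \cite{He,Av}. The role of double resonances is explained in \cite{CS,GSV}. Large deviations and semialgebraic elimination of frequencies come from \cite{BG,GS01,BGS1,BGS2}. The new steps are the continuation argument (Proposition \ref{prop_criterion} and Theorem \ref{th_thomas}), Lemma \ref{lemma_flat}, and the bound on the labels.

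\section{Large deviations on lines}\label{sec_lines}
In this section, $\om\in\DC(\kappa)$, and $F$ may be complex-valued on $\T^d$. Let $M$ be any number with
\begin{equation}\label{eq_M}
M>\log(3+|E|+\|F\|_r).
\end{equation}
Then $0\le u_n\le M$ and $|u_n(x+\om)-u_n(x)|\le2M/n$ for $|\im x|\le r$. Constants in this section depend only on $d,r,\kappa$, unless indicated otherwise. We write $|X|$ for the Lebesgue measure of $X$, and call powers of two {\it dyadic}. Put
$$
w_n(x)=\tfrac12\bigl(u_n(x)+u_n(x+n\om)\bigr)-u_{2n}(x)\in[0,M].
$$

\subsection{Known facts}
The following two statements are from \cite{BG,GS01}. We use them in the form given in \cite[Section 2.1]{GSV}, which covers complex $F$.

\begin{prop}\label{prop_ldt}
There are $\tau\in(0,1/2)$ and $n_0$ such that, for $n\ge n_0$,
$$|\{x\in\T^d\colon|u_n(x)-L_n|>Mn^{-\tau}\}|\le e^{-n^\tau}.$$
\end{prop}

\begin{prop}[Avalanche principle]\label{prop_ap}
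Let $B_1,\ldots,B_p\in\mathrm{SL}(2,\C)$, and put $\delta_i=\log\|B_i\|+\log\|B_{i+1}\|-\log\|B_{i+1}B_i\|$. If $\|B_i\|\ge\mu>p$ and $\delta_i<\frac12\log\mu$ for all $i$, then
$$
\log\|B_p\cdots B_1\|=\sum_{i=1}^p\log\|B_i\|-\sum_{i=1}^{p-1}\delta_i+O(p/\mu).
$$
\end{prop}

A semialgebraic set has {\it complexity} at most $B\ge2$ if it is described by at most $B$ polynomials of degree at most $B$. Subsets of tori are regarded as periodic sets and are restricted to a fixed large cube. We use the following facts, in which $C$ depends on the ambient dimension; see \cite{BPR}, \cite[Chapter 9]{Bo}, and \cite{Wo} for (S3).
\begin{enumerate}
\item[(S1)] A fixed first order formula, applied to sets of complexity $B$, defines a set of complexity $B^C$ with at most $B^C$ components.
\item[(S2)] In a family of complexity $B$, one can select a point in each non-empty fiber by a map of complexity $B^C$. This map is continuous outside a set of complexity $B^C$ with empty interior. A family with finite fibers is a union of $B^C$ graphs of such maps.
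\item[(S3)] Within a cube of side $\rho\ge\eta$ in $\R^n$, the $\eta$-neighborhood of the boundary of a set of complexity $B$ has measure at most $B^C\eta\rho^{n-1}$.
\end{enumerate}
By (S3), a set $X$ of complexity $B$ in a fixed cube contains a cube of side $|X|B^{-C}$, and its $\eta$-neighborhood has measure at most $|X|+B^C\eta$.

\begin{lemma}\label{lemma_orbit}
There is $R\ge10$ such that, for all large $k\ge M$, all $n\in[k^{R/3},k^R]$ and all $x\in\T^d$,
$$
\#\{|j|\le5n\colon|u_k(x+j\om)-L_k|>2Mk^{-\tau}\}\le n/k.
$$
\end{lemma}
\begin{proof}
The argument is standard \cite[Chapter 9]{Bo}. Approximate $F$ by polynomials up to an error $e^{-k^3}$. By Proposition \ref{prop_ldt}, the set $\{|u_k-L_k|>2Mk^{-\tau}\}$ lies in a set $X$ of complexity $k^C$ and measure at most $e^{-k^\tau}$. By the Erd\H os--Tur\'an--Koksma inequality, there is $c_0>0$ such that any cube of side $\eta=n^{-c_0}$ contains at most $Cn\eta^d$ of the points $x+j\om$. The set $X$ contains no such cube, so by (S3) it is covered by $k^C\eta^{1-d}$ of them. The count is therefore at most $k^Cn\eta\le n/k$ if $R$ is large.
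\end{proof}

For a function on $\R$, let $\|f\|=\sup_a\int_a^{a+1}|f|$, and let $\|f\|_{\rm BMO}$ be the supremum of its mean oscillations over intervals of length at most one. Part (2) below is a local form of the splitting lemma of \cite{BGS1}.

\begin{lemma}\label{lemma_sub}
Let $u$ be subharmonic in $|\im z|<1$, with $0\le u\le M$.
\begin{enumerate}
\item For $|y|\le1/4$, we have $\|u(\cdot+iy)-u\|\le CM|y|^{1/2}$.
\item If $\|u-\gamma\|\le\ep M$ for a constant $\gamma$ and a small $\ep$, then $\|u\|_{\rm BMO}\le CM\ep^{1/4}$.
\item For any $f$ with $\int_0^1|f|\le t/4$, we have
$$
|\{s\in[0,1]\colon|f(s)|>t\}|\le Ct^{-1}e^{-ct/\|f\|_{\rm BMO}}\int_0^1|f|.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), it suffices to work near $0$. By the Riesz representation, $u=p+g$ in $|z|\le1/2$. Here $p(z)=\int\log|z-\zeta|\,d\nu(\zeta)$, the measure $\nu\ge0$ has mass at most $CM$ and is supported in the unit disc, and $g$ is harmonic with $C^2$ norm at most $CM$. Claim (1) holds for $g$ and, uniformly in $\zeta$, for the kernel. Hence it holds for $u$.

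For (2), put $\rho=\ep^{1/2}$ and $\phi(s)=\rho(\rho^2-s^2)/(\rho^2+s^2)^2$. Integration by parts and a residue calculation give
$$
\int_\R\phi(s)\log|s-\xi-i\eta|\,ds=-\frac{\pi\rho(\rho+|\eta|)}{(\rho+|\eta|)^2+\xi^2}.
$$
Hence $\nu(\{|\zeta|\le\rho\})\le C|\int\phi p|$. On $[-\frac12,\frac12]$, write $p=(u-\gamma)+(\gamma-g)$. The first term contributes $O(M\ep/\rho)$ to the integral. The second contributes $O(M\rho)$, because $\phi$ is even and the integrals of $\phi$ and $s^2|\phi|$ over this interval are $O(\rho)$. The region $|s|>\frac12$ also contributes $O(M\rho)$. Thus $\nu(\{|\zeta|\le\rho\})\le CM\rho$.

Consider an interval of length at most $\ep^{3/4}$ centered at $0$. The potential of the part of $\nu$ in $|\zeta|\le\rho$ has mean oscillation $O(M\rho)$ on it, and the rest of $u$ has derivative $O(M/\rho)$. On longer intervals, the required bound follows directly from the hypothesis.

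For (3), take the Calder\'on--Zygmund decomposition of $|f|$ at height $t/4$. The stopping intervals have total length at most $4t^{-1}\int|f|$, and the mean of $|f|$ on each of them is at most $t/2$. Apply the John--Nirenberg inequality on each of them.
\end{proof}

\subsection{A finite-scale criterion}
For $\al\in\R^d$ with $|\al|=r$, define
$$
\|f\|_\al=\sup_{x\in\T^d}\int_0^1|f(x+s\al)|\,ds.
$$
This norm is translation invariant and dominates the mean of $|f|$. Lemma \ref{lemma_sub} applies to $z\mapsto u_n(x+z\al)$. It will be essential that $\ep$ below does not depend on $\ell$.

\begin{prop}\label{prop_criterion}
For every $K\ge1$, there are $\ep(K)>0$ and $\ell_*(K)$ with the following property. Suppose that \eqref{eq_M} holds, $\ell\ge\max(\ell_*(K),M)$ is dyadic, $M/K\le\gamma\le M$, and
\begin{equation}\label{eq_criterion}
\|u_k-\gamma\|_\al<\ep(K)M\quad\text{for all dyadic }k\in[\ell,\ell^R].
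\end{equation}
Then $L\ge\gamma/2$, and $\|u_n-L\|_\al\to0$ along dyadic $n$. Moreover, for all dyadic $n\ge n_1(\ell)$ and all $x\in\T^d$,
\begin{equation}\label{eq_lineldt}
|\{s\in[0,1]\colon|u_n(x+s\al)-L|>n^{-\sigma}\}|\le e^{-n^\sigma},
\end{equation}
where $\sigma=\sigma(d,r,\kappa)\in(0,1)$.
\end{prop}
\begin{proof}
We take $\ep=\ep(K)$ small, and then $\ell_*$ large. Let $k\ge\ell$, and suppose that a point $x$ satisfies
\begin{equation}\label{eq_good}
u_k(x+ik\om)\ge\gamma/2\quad(0\le i\le3),\qquad w_k(x+ik\om)\le\gamma/10\quad(0\le i\le2).
\end{equation}
Then Proposition \ref{prop_ap} with four blocks gives
\begin{equation}\label{eq_half}
w_{2k}(x)\le\tfrac12w_k(x+k\om)+Ce^{-\gamma k/2}.
\end{equation}
We prove by induction that $\|u_n-\gamma\|_\al\le3\ep M$ for all dyadic $n\ge\ell$. Let $n>\ell^R$, and assume this bound at all dyadic scales in $[\ell,n/2]$. Let $k_1$ be the least dyadic number with $k_1\ge n^{1/R}$, and put $k_0=k_1^2$.

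{\it Step 1: averages over the torus.} Let $k\in[\ell,n/4]$ be dyadic. Both $L_k$ and $L_{2k}$ are within $3\ep M$ of $\gamma$. By Proposition \ref{prop_ldt}, \eqref{eq_good} holds outside a set of measure $Ce^{-k^\tau}$. Integrating \eqref{eq_half}, we get
$$L_{2k}-L_{4k}\le\tfrac12(L_k-L_{2k})+CMe^{-k^\tau}.$$
Iteration from $k_1$ to $k_0$ gives $0\le L_{k_0}-L_{2k_0}\le CMk_0^{-1/2}$.

{\it Step 2: averages over the orbit of a segment.} Fix $x$. For dyadic $k\in[k_0,n]$, put
$$
D_k=\sum_{|j|\le5n-4k}\int_0^1|u_k(x+j\om+s\al)-L_{k_0}|\,ds,\qquad
W_k=\sum_{|j|\le5n-4k}\int_0^1w_k(x+j\om+s\al)\,ds.
$$
Apply Lemma \ref{lemma_orbit} at the scales $k_0$ and $2k_0$, for each $s$. Together with Step 1, it gives
$$
D_{k_0}+4W_{k_0}\le CMnk_0^{-\tau}\le CMn^{1-2\tau/R}.
$$
The definition of $w_k$ implies $D_{2k}\le D_k+W_k$.

Let $k\le n/4$. By the induction hypothesis, on every segment above, the functions $u_k-L_{k_0}$ and $w_k$ have $L^1$ norms at most $6\ep M\le\gamma/40$. Their BMO norms are at most $CM\ep^{1/4}$ by Lemma \ref{lemma_sub}(2). We estimate the measure of the set where \eqref{eq_good} fails by Lemma \ref{lemma_sub}(3) with $t=\gamma/10$. On this set we use $w_{2k}\le M$, and elsewhere we use \eqref{eq_half}. Summation over $j$ gives
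$$
W_{2k}\le(\tfrac12+\vartheta)W_k+\vartheta D_k+1,\qquad\vartheta=CK\exp(-cK^{-1}\ep^{-1/4}).
$$
Consequently,
$$D_{2k}+4W_{2k}\le(1+4\vartheta)(D_k+4W_k)+4.$$
Choose $\ep$ so that $6\vartheta\le\tau/R$. Since $(1+4\vartheta)^{\log_2n}\le n^{6\vartheta}$, we obtain
$$D_n\le D_{n/2}+W_{n/2}\le CMn^{1-\tau/R}.$$

{\it Step 3: a single segment.} Put $a=\tau/(2R)$. Some term of $D_n$ with $|j|\le n^{1-a}$ is at most $CMn^{-a}$. The shift by $j\om$ changes $u_n$ by at most $2Mn^{-a}$. Since $x$ was arbitrary,
\begin{equation}\label{eq_rate}
\|u_n-L_{k_0}\|_\al\le CMn^{-a}.
\end{equation}
The same estimate was obtained at all earlier scales above $\ell^R$. Take its mean and iterate the map $n\mapsto k_0$ until the interval $[\ell,\ell^R]$ is reached. This gives $|L_{k_0}-\gamma|\le\ep M+CM\ell^{-aR}\le2\ep M$. Together with \eqref{eq_rate}, this completes the induction.

It follows that $L\ge\gamma-3\ep M\ge\gamma/2$. Step 1 now applies at all scales and gives $L_{k_0}-L\le CMk_0^{-1/2}$. Hence $\|u_n-L\|_\al\le CMn^{-a}$. Parts (2) and (3) of Lemma \ref{lemma_sub}, with $t=Mn^{-a/8}$, give \eqref{eq_lineldt} with $\sigma=a/10$.
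\end{proof}

For fixed $r$ and $\kappa$, call a vector $\al$ with $|\al|=r$ {\it admissible} for $(F,\om,E)$ if the hypotheses of Proposition \ref{prop_criterion} hold with some $K,M,\gamma,\ell$. Call the triple {\it transversal} if every hyperplane through the origin contains an admissible vector.

These definitions make sense for all $\om\in\T^d$. Admissibility is an open condition on $(F,\om,E,\al)$, and the space of hyperplanes is compact. Therefore, transversal triples form an open set, and finitely many choices of $K,M,\gamma,\ell$ suffice near each of them.

\section{The real Fermi surface and the gap labels}\label{sec_real}
The goal of this section is the following result.

\begin{theorem}\label{th_gaps}
Let $F\in\mathcal A_r$ and $\kappa>0$. For almost every $\om\in\DC(\kappa)$, every $E$ such that $(F,\om,E)$ is transversal has a neighborhood that meets only finitely many gaps.
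\end{theorem}

We write $x=(y,s)$ with $y\in\T^{d-1}$, and put $\pr x=y$. Any other coordinate can play the role of $s$.

\subsection{Two lemmas on semialgebraic sets}
The first lemma says that, in a one-parameter family of thin sets, only flat pieces can overlap with many of their translates.

\begin{lemma}\label{lemma_flat}
There is $C_0$ with the following property. Let $Z(E)\subset\T^d$, $E\in I\subset\R$, be a family of complexity $B$ with $|Z(E)|\le\delta$, and let $Y(E)$ be the $\delta$-neighborhood of $Z(E)$. Suppose that $\mu\le1/B$, $\delta\le\mu^{C_0}$, and that the set
$$
\mathcal T=\{t\in\T^d\colon\pr\bigl(Y(E)\cap(Y(E)-t)\bigr)\text{ contains a cube of side }\mu\text{ for some }E\in I\}
$$
has measure at least $\mu$. Then, for some $E$, the $\delta^{1/3}$-neighborhood of $Z(E)$ contains a flat $(d-1)$-dimensional disc of radius $\mu^{C_0}$.
\end{lemma}
\begin{proof}
We absorb constants and powers of $B$ into powers of $\mu$. Every cube of side $\mu$ contains a cube of a fixed grid with mesh comparable to $\mu$. Hence one grid cube $Q$ serves for a set of $t$ of complexity $B^C$ and measure at least $\mu^C$. By (S2) and (S3), the corresponding energy can be selected as a continuous function $E(t)$ on a cube of side $\mu^C$.

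Let $E$ be a median of this function, and let $\Lambda$ be the $\delta$-neighborhood of the level set $\{E(t)=E\}$. Either this level set has at least a quarter of the volume of the cube, or it separates two sets that do. By the isoperimetric inequality in the cube, $|\Lambda|\ge\delta\mu^C$.

Let $Y'$ be the $2\delta$-neighborhood of $Z(E)$, and let $Y'_y$ be its sections. Then $|Y'|\le\delta\mu^{-C}$ and
\begin{equation}\label{eq_diff}
t_d\in Y'_{y+t'}-Y'_y\qquad\text{for all }(t',t_d)\in\Lambda,\ y\in Q.
\end{equation}
Given $t'$, Chebyshev's inequality provides $y\in Q$ for which both sections have measure at most $\delta\mu^{-C}$. Each section has at most $B^C$ components, so the right hand side of \eqref{eq_diff} has measure at most $\delta\mu^{-C}$. It follows that $|\pr\Lambda|\ge\mu^C$. Using (S2), select $t_d=q(t')$ on $\pr\Lambda$.

By (S2), the endpoints of the components of $Y'_y$ are the values of $B^C$ bounded functions $p_i(y)$ of complexity $B^C$. Outside a set of pairs $(y,t')$ of measure $\delta^{1/2}\mu^{-C}$, both sections in \eqref{eq_diff} have measure at most $\delta^{1/2}$. Hence, for some $i$ and $j$,
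$$
|p_i(y)+q(t')-p_j(y+t')|\le2\delta^{1/2}
$$
on a set of pairs of measure at least $\mu^C$. This set contains a cube of side $8\rho\ge\mu^C$, with center $(y_0,t_0')$.

Compare the pairs $(y+a,t'_0)$ and $(y,t'_0+a)$. We see that $p_i(y+a)-p_i(y)$ is independent of $y$ up to $O(\delta^{1/2})$. Thus $g(a)=p_i(y_0+a)-p_i(y_0)$ satisfies
$$
g(a+b)=g(a)+g(b)+O(\delta^{1/2}),\qquad a,b\in[0,\rho]^{d-1}.
$$
We finish with the classical stability argument for Cauchy's functional equation. Subtract a linear function so that $g(\rho e_k)=0$ for all $k$. On each coordinate segment $[0,\rho]$, we have $g(a)=\frac12g(2a)+O(\delta^{1/2})$ for $a\le\rho/2$, and $g(a)=-g(\rho-a)+O(\delta^{1/2})$ for $a\ge\rho/2$. Since $g$ is bounded, it is $O(\delta^{1/2})$ on these segments, and therefore on $[0,\rho]^{d-1}$. So the graph of $p_i$ over a cube of side $\rho$ is within $O(\delta^{1/2})$ of the graph of an affine function.
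\end{proof}

The second lemma is a form of the steep planes lemma of \cite{BG,BGS2}.

\begin{lemma}\label{lemma_steep}
Let $\mathcal T_\om\subset\T^d$ be a family of complexity $B$, with $\om$ in a cube $\Omega$, and let $\mu<1$. The set of $\om$ such that $|\mathcal T_\om|\le\mu$ and $m\om\in\mathcal T_\om$ for some integer $m$ with $1\le N\le|m|\le N'$ has measure at most
$$B^C/N+(BN')^C\mu^{1/(2d)}.$$
\end{lemma}
\begin{proof}
Put $\rho=\mu^{1/(2d)}$ and $\eta=\rho NB^{-C_1}$, where $C_1$ is large. We may assume $\rho N'\le1$. Let $\Omega'$ be the set of $\om$ for which there are $\om'\in\Omega$ and $t\in\mathcal T_{\om'}$ with $|\om'-\om|_\infty\le\rho$ and $\dist(t,\mathcal T_\om)>\eta$. Select such a point $t(\om)\in[0,2\pi)^d$ by (S2).

If the corresponding $\om'$ also lies in $\Omega'$, then $|t(\om)-t(\om')|>\eta$. Hence every $\om\in\Omega'$ is within $C\rho$ of the boundary of $\Omega'$, or of the boundary of one of the $O(1/\eta)$ sets $\{t_i(\om)>j\eta/d\}$. By (S3), $|\Omega'|\le B^C\rho/\eta=B^{C+C_1}/N$.

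Let $\Omega_m=\{\om\in\Omega\colon m\om\in\mathcal T_\om\}$. This set has complexity $(BN')^C$. Suppose that $\om\notin\Omega'$, $|\mathcal T_\om|\le\mu$, and $\om+[-\rho,\rho]^d\subset\Omega_m$. Then the cube $m\om+[-\rho N,\rho N]^d$ lies in the closed $\eta$-neighborhood of $\mathcal T_\om$. By (S3),
$$(2\rho N)^d\le\mu+B^C\eta(\rho N)^{d-1},$$
which is false for large $C_1$. Thus each frequency in question lies in $\Omega'$ or within $C\rho$ of the boundary of some $\Omega_m$. Apply (S3) once more.
\end{proof}

\subsection{Double resonances}
The transversal pairs $(\om,E)$ can be covered by countably many open boxes $\Omega\times I$, on each of which Proposition \ref{prop_criterion} applies with uniform constants. It suffices to consider one box. There is then $\gamma_0>0$ such that, for all $\om\in\Omega\cap\DC(\kappa)$ and $E\in I$, we have $L\ge2\gamma_0$, and every hyperplane contains a vector $\al$ satisfying \eqref{eq_lineldt} for all large dyadic $n$. From now on, constants may depend on $F$ and on the box.

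For large dyadic $\ell$, put $\eta_\ell=\ell^{-\sigma/2}$ and
\begin{align*}
X_\ell&=\{x\colon u_\ell(x)\le\gamma_0+4\eta_\ell\ \text{ or }\ w_\ell(x)\ge\eta_\ell\},\\
X^*_\ell&=\{x\colon u_\ell(x)\le\gamma_0+5\eta_\ell\ \text{ or }\ w_\ell(x)\ge\eta_\ell/2\}.
\end{align*}
The closed set $X_\ell$ is our finite-scale Fermi surface. Its $e^{-\ell^2}$-neighborhood lies in $X^*_\ell$. Polynomial approximation of $F$ gives sets $Z_\ell$ with $X_\ell\subset Z_\ell\subset X_\ell^*$, which have complexity $\ell^C$ jointly in $(x,\om,E)$. For $\om\in\DC(\kappa)$, the estimate \eqref{eq_lineldt} gives
\begin{equation}\label{eq_thin}
|\{s\in[0,1]\colon x+s\al\in X_\ell^*\}|\le3e^{-\ell^\sigma}\quad\text{for all }x,\qquad|X_\ell^*|\le Ce^{-\ell^\sigma}.
\end{equation}

We need two consequences of Proposition \ref{prop_ap}. First, if $1\le p\le k^C$ and $x+jk\om\notin X_k$ for $0\le j<p$, then
\begin{equation}\label{eq_growth}
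u_{pk}(x)\ge\gamma_0+\eta_k.
\end{equation}
Second, let $\ell=pk\ge k^2$ be dyadic, and suppose that $x+jk\om\notin X_k$ for $0\le j<2p$. Apply the proposition to the whole product and to its two halves. Only the middle defect survives in $w_\ell$, so $2\ell w_\ell(x)\le2k\eta_k+1$. Together with \eqref{eq_growth}, this shows that $x\notin X_\ell^*$. Therefore,
\begin{equation}\label{eq_nested}
X_\ell^*\subset\bigcup_{0\le j\le2\ell}(X_k-j\om),\qquad k^2\le\ell\le k^C.
\end{equation}

Put $\delta=e^{-\ell^\sigma/4}$ and $\mu=e^{-(\log\ell)^2}$, and let $Y_\ell$ be the $\delta$-neighborhood of $Z_\ell$.

\begin{prop}\label{prop_double}
There is an integer $D\ge5$ such that the following holds for almost every $\om\in\Omega\cap\DC(\kappa)$. For all dyadic $\ell\ge\ell(\om)$, all $E\in I$ and all integers $m$ with $\ell^D\le|m|\le20\ell^{2D}$,
$$
|\pr(Y_\ell\cap(Y_\ell-m\om))|\le\ell^C\mu.
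$$
\end{prop}
\begin{proof}
Let $\om\in\Omega\cap\DC(\kappa)$, and let $k$ be the largest dyadic number with $k\le\ell^{\sigma/3}$. Then $\delta^{1/3}\le e^{-k^2}$. By \eqref{eq_nested}, the $\delta^{1/3}$-neighborhood of $Z_\ell$ is covered by $2\ell+1$ translates of $X_k^*$. By \eqref{eq_thin}, it contains no segment longer than $C\ell e^{-k^\sigma}$ in any of the directions $\al$. Every hyperplane contains one of these directions. Hence this neighborhood contains no flat disc of radius $\mu^{C_0}$.

Let $\mathcal T_\om$ be the set from Lemma \ref{lemma_flat}, built from $Z_\ell$. We have shown that $|\mathcal T_\om|\le\mu$. By (S1), the family $\mathcal T_\om$ has complexity $\ell^C$. By Lemma \ref{lemma_steep}, if $D$ is large, then $m\om\notin\mathcal T_\om$ for all $m$ in the stated range, except for a set of $\om$ of measure $1/\ell$. These bounds are summable over dyadic $\ell$, so the Borel--Cantelli lemma applies. Finally, by (S3), a set of complexity $\ell^C$ that contains no cube of side $\mu$ has measure at most $\ell^C\mu$.
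\end{proof}

\subsection{Proof of Theorem \ref{th_gaps}}
We recall two classical facts. If $E\notin\Sigma$, then the cocycle $A$ is uniformly hyperbolic \cite{Jo}. Its unstable direction is a continuous map $U\colon\T^d\to\R P^1$, whose degrees along the coordinate circles form a vector $\mathbf n(E)\in\Z^d$. By the gap labelling theorem \cite{JM,DS,He}, the integrated density of states at $E$ equals $\ip{\mathbf n(E)}\om/2\pi$ modulo $1$, for a suitable orientation of $\R P^1$. The integrated density of states takes distinct values in $(0,1)$ on distinct gaps. Hence distinct gaps have distinct labels $\mathbf n$.

Fix $\om$ satisfying Proposition \ref{prop_double} for all $d$ coordinate projections. It suffices to bound $\mathbf n(E)$ uniformly in $E\in I\setminus\Sigma$. We bound the last component; the others are treated in the same way.

{\it Choice of a loop.} Take a large dyadic $\ell_0$, independent of $E$. Put $\ell_{i+1}=\ell_i^2$ and $N_i=\ell_i^D$, so that $N_{i+1}=N_i^2$. Let $\delta_0$ be the value of $\delta$ at the scale $\ell_0$. Given $E$, we can choose $y\in\T^{d-1}$ so that the loop $x(s)=(y,s)$ has the following properties.
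\begin{enumerate}
\item[(a)] For all $i\ge0$ and all $s$, the set $\{|j|\le10N_{i+1}\colon x(s)+j\om\in Y_{\ell_i}\}$ has diameter less than $N_i$.
\item[(b)] The set of $s$ such that $x(s)+j\om\in X_{\ell_0}$ for some $|j|\le10N_1$ has measure less than $\delta_0/10$.
\end{enumerate}
Indeed, by Proposition \ref{prop_double}, property (a) fails on a set of $y$ of measure at most $\sum_i\ell_i^Ce^{-(\log\ell_i)^2}$. By \eqref{eq_thin}, property (b) fails on a set of measure at most $CN_1\delta_0^3$.

{\it Direction fields.} Interpolate the cocycle in the discrete variable by
$$
\Phi_{j+\xi}(x)=\begin{pmatrix}1&\xi(E-F(x+j\om))\\0&1\end{pmatrix}
\begin{pmatrix}\cos\frac{\pi\xi}2&-\sin\frac{\pi\xi}2\\ \sin\frac{\pi\xi}2&\cos\frac{\pi\xi}2\end{pmatrix}A_j(x),\qquad0\le\xi\le1,
$$
where $A_0$ is the identity and $A_{-j}(x)=A_j(x-j\om)^{-1}$. For real $k>0$ and $(t,s)\in\R\times\T$, let
$$P_k(t,s)=\Phi_t(x(s))\Phi_{t-k}(x(s))^{-1}.$$
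Whenever $\|P_k\|>1$, let $U_k(t,s)\in\R P^1$ be the major axis of the image of the unit circle under $P_k$. It is continuous in $(k,t,s)$.

Call a point $(t,s)$ {\it $i$-regular} if $x(s)+j\om\notin X_{\ell_i}$ for all integers $j$ with $|j-t|<N_i$. At such a point, and for $k\le\ell_i^4$, the matrix $P_k$ is a product of at least $k/\ell_i-2$ consecutive blocks to which \eqref{eq_growth} applies, and of two factors with norms at most $e^{C\ell_i}$. Hence
\begin{equation}\label{eq_P}
\|P_k(t,s)\|\ge2\qquad\text{at $i$-regular points, for all real }k\in[\ell_{i+1},\ell_{i+2}].
\end{equation}
We construct closed curves $\Gamma_i$ which consist of $i$-regular points, lie in $|t|\le3N_i$, and wind once around the cylinder $\R\times\T$. Let $n_i$ be the degree of $U_{\ell_{i+1}}$ along $\Gamma_i$.

{\it The initial curve.} Divide the circle into $O(1/\delta_0)$ arcs shorter than $\delta_0$, with endpoints outside the set in (b). For a given arc, consider all $|j|\le10N_1$ such that $x(s)+j\om\in X_{\ell_0}$ somewhere on it. For each such $j$, we have $x(s)+j\om\in Y_{\ell_0}$ on the whole arc. By (a), these $j$ form a set of diameter less than $N_0$. Therefore, one of the two copies of the arc at $t=\pm2N_0$ is $0$-regular.

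Join these copies by segments in the $t$ direction at the endpoints of the arcs. These segments are also $0$-regular. The resulting curve $\Gamma_0$ has length at most $CN_0/\delta_0$. By \eqref{eq_P}, the field $U_{\ell_1}$ has Lipschitz constant at most $e^{C\ell_1}$ along it. Thus $|n_0|\le C(\ell_0)$, uniformly in $E$.

{\it The inductive step.} Parametrize $\Gamma_i$ as $(t(\xi),s(\xi))$. Let $\Xi_\pm$ be the set of $\xi$ for which there is $|j|\le10N_{i+1}$ with
$$x(s(\xi))+j\om\in X_{\ell_i},\qquad\pm(t(\xi)-j)\ge N_i.$$
The sets $\Xi_\pm$ are closed, and they are disjoint by (a). Choose a continuous function $\chi$ with values in $[-1,1]$, equal to $\pm1$ on $\Xi_\pm$. Consider the homotopy
$$
\bigl(t(\xi)+2vN_{i+1}\chi(\xi),\ s(\xi)\bigr),\qquad0\le v\le1,
$$
and let $\Gamma_{i+1}$ be its final curve.

The homotopy stays in $|t|\le3N_{i+1}$. It moves each point away from all $|j|\le10N_{i+1}$ with $x(s)+j\om\in X_{\ell_i}$. Hence all intermediate curves are $i$-regular. On $\Gamma_{i+1}$, we have $x(s)+j\om\notin X_{\ell_i}$ whenever $|j-t|<2N_{i+1}$. By \eqref{eq_nested}, this curve is $(i+1)$-regular.

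By \eqref{eq_P}, the degree of $U_{\ell_{i+1}}$ is preserved during the homotopy. Also by \eqref{eq_P}, the degree of $U_k$ along $\Gamma_{i+1}$ is constant for $k\in[\ell_{i+1},\ell_{i+2}]$. Therefore, $n_{i+1}=n_i$.

{\it Conclusion.} Since the cocycle is uniformly hyperbolic, $U_k(t,s)$ converges to $\Phi_t(x(s))U(x(s))$ as $k\to\infty$, uniformly on the cylinder. The limit is continuous on the whole cylinder, so its degree along every $\Gamma_i$ is the last component of $\mathbf n(E)$. This component therefore equals $n_i$ for large $i$. Hence it equals $n_0$, which is bounded uniformly in $E$.\qed

\section{The complex Fermi surface and the proofs of the main results}\label{sec_complex}
Let $F$ be a real trigonometric polynomial of rank at least two. Consider any subset of $\supp\hat F$ that has at least two points and lies on a line not passing through the origin. Write the corresponding part of the Fourier sum as
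\begin{equation}\label{eq_edge}
a(x)=e^{i\ip{m_0}x}b(\ip\nu x),
\end{equation}
where $m_0,\nu\in\Z^d$ are linearly independent and $b$ is a trigonometric polynomial of one variable. Denote by $\Omega_F$ the set of $\om$ such that, for every such subset and all real zeros $\xi,\xi'$ of $b$,
\begin{gather}
\inf_{j\ne0}\,j^2\dist(\xi-\xi'+j\ip\nu\om,2\pi\Z)>0,\label{eq_sep}\\
e^{i\ip{m_0}\om}b(\xi+\ip\nu\om)+e^{-i\ip{m_0}\om}b(\xi-\ip\nu\om)\ne0.\label{eq_nonzero}
\end{gather}
These are finitely many conditions, and each holds almost everywhere. For \eqref{eq_nonzero}, this follows from the linear independence of $m_0$ and $\nu$. The next theorem is our answer to Question (2).

\begin{theorem}\label{th_thomas}
If $\om\in\Omega_F\cap\DC(\kappa)$ and $L(E)>0$, then $(F,\om,E)$ is transversal.
\end{theorem}

\subsection{Large imaginary quasimomenta}
Fix a hyperplane $\Pi$ through the origin. The orthogonal projection of $\supp\hat F$ onto $\Pi$ is symmetric about $0$. It contains a non-zero point, since the rank of $F$ is at least two. Choose $\al\in\Pi$ with $|\al|=r$ so that $\ip\cdot\al$ is injective on this projection. Put
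$$
\beta=\max_{m\in\supp\hat F}\ip m\al>0,\qquad a(x)=\sum_{\ip m\al=\beta}\hat F(m)e^{i\ip mx}.
$$
The frequencies of $a$ lie on a line orthogonal to $\Pi$. Thus $a$ is either a single exponential or has the form \eqref{eq_edge}. Let $F^y=F(\cdot-iy\al)$, and denote the corresponding quantities by $u_n^y$ and $L^y$.

\begin{lemma}\label{lemma_infinity}
Let $\om\in\Omega_F\cap\DC(\kappa)$ and $E\in\R$. Then $\al$ is admissible for $(F^Y,\om,E)$ for some $Y>0$.
\end{lemma}
\begin{proof}
Let $\ell\to\infty$ be dyadic, and put $Y=\ell^{1/2}$. We take $K=2$, $\gamma=\beta Y$ and $M=\beta Y+C$. Since $u_k^Y\le M$, it suffices to prove that
\begin{equation}\label{eq_goal}
\int_0^1u_k^Y(x+s\al)\,ds\ge\beta Y-o(Y),
\end{equation}
uniformly in $x\in\T^d$ and $k\in[\ell,\ell^R]$. In the rectangle $|\re z|\le2$, $|\im z+Y|\le1$, we have
$$
F(x+j\om+z\al)-E=e^{i\beta z}\bigl(a(x+j\om)+O(e^{-cY})\bigr).
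$$
Call $j\in[0,k-1]$ {\it exceptional} if $|a(x+j\om)|<e^{-\sqrt Y}$. This can happen only in the case \eqref{eq_edge}, and then $\ip\nu{x+j\om}$ is within $Ce^{-c\sqrt Y}$ of a real zero of $b$. By \eqref{eq_sep}, there is at most one exceptional site.

On an interval of $p$ non-exceptional sites, the restriction of $h(x+z\al)-E$ is diagonally dominant. Its determinant has modulus at least $e^{p(\beta Y-2\sqrt Y)}$. Each diagonal entry of its inverse equals the reciprocal of the corresponding diagonal entry, up to a factor $1+o(1)$.

Up to signs, the entries of $A_k$ are the determinants of the restrictions to $[0,k-1]$, with none, one or both of the endpoints removed. This proves \eqref{eq_goal} unless there is an exceptional site $j$ with $0<j<k-1$.

In that case, put $x'=x+j\om$. The determinant on $[0,k-1]$ is the product of the determinants on $[0,j-1]$ and $[j+1,k-1]$ and of the Schur complement
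$$
g(z)=F(x'+z\al)-E-e^{-i\beta z}\left(\frac1{a(x'+\om)}+\frac1{a(x'-\om)}\right)+o(e^{-\beta Y}).
$$
By \eqref{eq_sep} and \eqref{eq_nonzero}, the expression in parentheses is bounded and bounded away from zero. The coefficient of $e^{-i\beta z}$ in $F(x'+z\al)$ is $\overline{a(x')}=o(1)$. Hence
$$g(z)=\sum_\lambda p_\lambda e^{i\lambda z}+o(e^{-\beta Y}),$$
where $\lambda$ runs over a fixed finite set and $|p_{-\beta}|\ge c$.

Let $G=\max_\lambda|p_\lambda|e^{\lambda Y}\ge ce^{-\beta Y}$. On a fixed complex neighborhood of $[0,1]$, the holomorphic function $g(\cdot-iY)/G$ is within $o(1)$ of a compact family of non-zero exponential sums. Therefore,
$$
\int_0^1\log|g(s-iY)|\,ds\ge\log G-C\ge-\beta Y-C.
$$
The left hand side of \eqref{eq_goal} is thus at least $(1-2/k)\beta Y-O(\sqrt Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{th_thomas}}
The mean of $u_n(x+z\al)$ over $x\in\T^d$ is subharmonic in $z$ and independent of $\re z$. Hence $L^y$ is convex in $y$. It is also even, since $F$ is real. Therefore, $L^y\ge L(E)>0$ for all $y$.

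Take $Y$ from Lemma \ref{lemma_infinity}. Choose a single $M$ that satisfies \eqref{eq_M} for all $F^y$ with $0\le y\le Y$, and put $K=M/L(E)$. Let $J$ be the set of $y\in[0,Y]$ for which $\al$ is admissible for $(F^y,\om,E)$. Then $Y\in J$.

If $y\in J$, then $\|u_n^y-L^y\|_\al\to0$ along dyadic $n$, by Proposition \ref{prop_criterion}. Lemma \ref{lemma_sub}(1) gives
$$
\limsup_{n\to\infty}\|u_n^{y'}-L^y\|_\al\le CM|y-y'|^{1/2}<\ep(K)M
$$
for all $y'\in[0,Y]$ with $|y-y'|\le c\,\ep(K)^2$. Thus \eqref{eq_criterion} holds for $F^{y'}$, with $\gamma=L^y$ and any sufficiently large $\ell$. So $y'\in J$.

The length of this step does not depend on $y$. After finitely many steps we obtain $0\in J$. Since $\Pi$ was arbitrary, the triple $(F,\om,E)$ is transversal.\qed

\subsection{Proofs of Theorems \ref{th_main} and \ref{th_generic}}
The first claim of Theorem \ref{th_main} follows from Theorems \ref{th_gaps} and \ref{th_thomas}, applied with $\kappa=1/j$, $j=1,2,\ldots$. The second claim follows because $\Sigma$ is compact and contains the endpoints of all gaps.

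We turn to Theorem \ref{th_generic}. Let $F_0$ be a trigonometric polynomial of rank at least two, and let $j\ge1$. Choose $\kappa$ and a compact set $\Omega_j(F_0)\subset\Omega_{F_0}\cap\DC(\kappa)$ whose complement has measure less than $2^{-j}$. The triples that are transversal for this $\kappa$, or satisfy $L<1/j$, form an open set. By Theorem \ref{th_thomas}, this set contains $\{F_0\}\times\Omega_j(F_0)\times[-j,j]$. By compactness, it contains $\mathcal U_j(F_0)\times\Omega_j(F_0)\times[-j,j]$ for some open neighborhood $\mathcal U_j(F_0)$ of $F_0$.

The polynomials $F_0$ are dense in $\mathcal A_r$. Hence $\mathcal G=\bigcap_j\bigcup_{F_0}\mathcal U_j(F_0)$ is a dense $G_\delta$ set. Given $F\in\mathcal G$, choose $F_j$ with $F\in\mathcal U_j(F_j)$. Almost every $\om$ lies in $\Omega_j(F_j)$ for all large $j$. For such $\om$, every $E$ with $L(E)>0$ gives a transversal triple for one of countably many values of $\kappa$ with $\om\in\DC(\kappa)$. It remains to apply Theorem \ref{th_gaps}.\qed

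\subsection{Proof of Corollary \ref{cor_explicit}}
We use Herman's argument \cite{He}. Let $\al\in\Z^d$ be such that $\beta=\max_{m\in\supp\hat F}\ip m\al>0$, and define $a(x)$ as above. The upper left entry of $A_n(x+z\al)$ is a Laurent polynomial in $e^{iz}$, with leading coefficient $\pm\prod_{j=0}^{n-1}a(x+j\om)$. By Jensen's formula, $L(E)$ is at least the mean of $\log|a|$ over $\T^d$, for every $E$.

In case (1), choose $\al$ so that the maximum is attained only at the given vertex $m$. Then $L\ge\log|\hat F(m)|>0$.

In case (2), we may assume $\lambda\ne0$. The operator is $\lambda$ times \eqref{eq_H} with $F=2\lambda^{-1}(\cos x_1+\ldots+\cos x_d)$. Taking $\al=(1,\ldots,1)$, we get $L\ge\log(\mathfrak m_d/|\lambda|)>0$. In both cases, Theorem \ref{th_main} applies.\qed

\end{document}
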